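\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb,amsmath,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Sg}{\mathscr{S}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Classification and uniqueness of blow-ups\\ in the unstable obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This article concerns the unstable obstacle problem
\begin{equation*}
\Delta u=-\chi_{\{u>0\}} \quad\textrm{in } B_1\subset\R^n
\end{equation*}
at its singular points, where $u$ and $\nabla u$ vanish but $u$ does not have quadratic growth.
In every dimension we prove that $u(x_0+rx)/(r^2|\ln r|)$ converges as $r\to0$, and that the limit is a
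rotation of one of $n(n-1)/2$ explicit polynomials, all of which occur. Such a description was known
for $n\leq3$. We also obtain a rate of convergence, optimal at all singularities other than crosses,
and show that the points of each type lie locally on a $C^1$ manifold.

Uniqueness persists for variable coefficients whose modulus of continuity satisfies
$\int_0\omega(r)(r|\ln r|)^{-1}dr<\infty$. A counterexample shows that this condition is sharp.
\end{abstract}

\section{Introduction}

Let $n\geq2$. We study the unstable obstacle problem
\begin{equation}\label{model}
\Delta u=-\chi_{\{u>0\}} \quad\textrm{in } B_1\subset\R^n,
\end{equation}
and the more general equation
\begin{equation}\label{eq}
\Delta u=f-g\chi_{\{u>0\}} \quad\textrm{in } B_1,
\end{equation}
where $f$ and $g>0$ are continuous. These equations describe travelling waves in solid combustion and
optimal composite membranes, see Section 2.1. The free boundary is a $C^{1,\alpha}$ hypersurface away from
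the set $\Sigma=\{u=|\nabla u|=0\}$. The jump in \eqref{eq} has the opposite sign to the one in the classical
obstacle problem, and solutions need not be $C^{1,1}$. By the singular set we mean
\begin{equation*}
\Sg=\Big\{x_0\in\Sigma \ \Big|\ \limsup_{r\to0}\ r^{-2}\sup_{B_r(x_0)}|u|=\infty\Big\}.
\end{equation*}

The first solution of \eqref{model} with $\Sg\neq\emptyset$ was found by Andersson and Weiss \cite{AW06}.
Monneau and Weiss \cite{MW07} showed that the normalized blow-ups at a point of $\Sg$ converge, through
subsequences, to homogeneous harmonic polynomials of degree two. This leaves two questions: which polynomials
appear, and does the limit depend on the subsequence? Andersson, Shahgholian and Weiss answered them for $n=2$
in \cite{ASW10} and for $n=3$ in \cite{ASW12}. In $\R^3$ the limit is unique, and up to a rotation and a positive factor
it is either the cross $x_1^2-x_3^2$ or $\pm(x_1^2+x_2^2-2x_3^2)$. Their proof relies on explicit computations of
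Fourier coefficients along a one-parameter family of polynomials. In higher dimensions they treated
the points where a blow-up is a cross \cite{ASW13}. As far as we know, both questions have remained open at all other
singular points when $n\geq4$.

Our purpose is to answer them in every dimension. For integers $p,q\geq1$ with $p+q\leq n$, let
\begin{equation}\label{Q}
Q_{p,q}(x)=c_{p,q}\left(\frac{x_1^2+\dots+x_p^2}{p}-\frac{x_{n-q+1}^2+\dots+x_n^2}{q}\right),
\end{equation}
where
\begin{equation*}
c_{p,q}=\frac{\Gamma(\frac{p+q}{2})}{\Gamma(\frac p2)\Gamma(\frac q2)}
\Big(\frac{p}{p+q}\Big)^{p/2}\Big(\frac{q}{p+q}\Big)^{q/2}.
\end{equation*}
Suppose that $f$ and $g$ have a modulus of continuity $\omega$ with
\begin{equation}\label{dini}
\int_0^{1/2}\frac{\omega(r)}{r|\ln r|}\,dr<\infty,
\end{equation}
which is weaker than the Dini condition. Our main result, Theorem \ref{main}, says that for every $x_0\in\Sg$
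there are a pair $(p,q)$, called the type of $x_0$, and an orthogonal matrix $R$ such that
\begin{equation*}
\frac{u(x_0+rx)}{r^2|\ln r|}\to g(x_0)\,Q_{p,q}(Rx)\quad\textrm{in } C^1(\overline{B_1}) \textrm{ as } r\to0.
\end{equation*}
In particular the free boundary has a unique tangent cone at $x_0$.
For H\"older coefficients the error is $O(|\ln r|^{-\gamma})$ with $\gamma=2/(2+\max\{p,q\})$
(Theorem \ref{rate}). The points of type $(p,q)$ lie locally on a $C^1$ manifold of dimension $n-p-q$
(Theorem \ref{strata}). Every type occurs for \eqref{model}, and $\gamma$ is optimal whenever
$(p,q)\neq(1,1)$ (Theorem \ref{exist}). We do not study the points of $\Sigma\setminus\Sg$, where $u$ has
quadratic growth.

The starting point of the proof is the approach used by Aleksanyan \cite{A16} for the optimal switching problem,
which goes back to \cite{ALS13} and \cite{ASW10}. Since $\Delta u$ is bounded, $D^2u$ is in $BMO$. Hence in $B_r(x_0)$
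the solution differs by $O(r^2)$ from the quadratic polynomial given by the average of $D^2u$, and one only needs to know
how this polynomial changes with $r$. At the meeting points in \cite{A16} the changes are summable over dyadic
scales. At our singular points they are not. As observed in \cite{ASW10,ASW12}, they are determined to leading order by
the positivity set of the polynomial itself, and they produce logarithmic growth.

We write this evolution as a perturbed gradient flow of symmetric matrices. The gradient commutes with the
matrix, so only the perturbation can rotate the eigenspaces. To find the equilibria we do not compute Fourier coefficients.
We express the gradient through the density of a quadratic form in Gaussian variables, which is unimodal by a theorem
of Yamazato \cite{Y78}. This leaves room for just one positive and one negative eigenvalue.
Exponential variables and unimodality were used in a similar way by Sz\'ekely and Bakirov \cite{SB03} to find
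extremal probabilities for Gaussian quadratic forms.

Finally we show that \eqref{dini} is the right assumption. For every concave modulus that violates it, we construct a
solution whose blow-up is not unique.

Section 2 collects the results that we quote. Section 3 deals with the finite-dimensional problem.
Section 4 contains the blow-up analysis and the main theorem, and Section 5 contains the examples.

\section{Background material}

Here we fix the setting and recall three classical theorems.

\subsection{The unstable obstacle problem}

For the combustion model behind \eqref{model} we refer to \cite{MW07}. In the composite membrane problem
\cite{CGIKO00,CK08,S07}, the optimal eigenfunction $\phi>0$ solves
$-\Delta\phi+a\chi_{\{\phi\leq c\}}\phi=\Lambda\phi$ with constants $a,c,\Lambda>0$. Then $u=\phi-c$ solves
\eqref{eq} with the locally Lipschitz coefficients $f=(a-\Lambda)\phi$ and $g=a\phi$, so all the results of Section 4
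apply to it. Further unstable problems arise in optimal control theory \cite{FMP26}.

Throughout the paper $u\in L^\infty(B_1)\cap W^{2,2}_{loc}(B_1)$ solves \eqref{eq} a.e.,
the functions $f,g$ are bounded, $\inf g>0$, and
\begin{equation*}
|f(x)-f(y)|+|g(x)-g(y)|\leq\omega(|x-y|),
\end{equation*}
where $\omega$ is nondecreasing and $\omega(0+)=0$. Condition \eqref{dini} is assumed only where it is stated.

We denote by $\M$ the space of symmetric $n\times n$ matrices with trace zero, with the scalar product
$A:B=\operatorname{tr}(AB)$ and the corresponding norm. Integrals with respect to $d\sigma$ are taken over
$\theta\in\partial B_1$, and $\sigma$ is the surface measure normalized to have total mass one.

\subsection{$BMO$-estimates and Whitney's theorem}

Let $(w)_{r,x}$ be the average of $w$ over $B_r(x)$. The Calder\'on--Zygmund estimates and the
John--Nirenberg inequality give the following, see \cite{GT,S93}.

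\begin{theorem}\label{bmo}
Let $w$ and $\Delta w$ be bounded in $B_1$, and let $1\leq l<\infty$. Then $w\in W^{2,l}_{loc}(B_1)$, and for
every ball $B_r(x)\subset B_{3/4}$
\begin{equation*}
\Big(r^{-n}\int_{B_r(x)}|D^2w-(D^2w)_{r,x}|^l\Big)^{1/l}\leq
C_{n,l}\big(\|\Delta w\|_{L^\infty(B_1)}+\|w\|_{L^\infty(B_1)}\big).
\end{equation*}
\end{theorem}

We use Whitney's extension theorem \cite{W34} in the following form.

\begin{theorem}\label{whitney}
Let $D\subset\R^k$, and let $\phi:D\to\R^l$ and $\Phi:D\to\R^{l\times k}$ be bounded. Assume that
\begin{equation*}
|\Phi(z')-\Phi(z)|+\frac{|\phi(z')-\phi(z)-\Phi(z)(z'-z)|}{|z'-z|}\to0
\end{equation*}
as $|z'-z|\to0$, uniformly for distinct $z,z'\in D$. Then $\phi$ extends to a $C^1$ map on $\R^k$.
\end{theorem}

\subsection{Unimodal distributions}

A probability distribution on $\R$ with characteristic function $\varphi$ is called self-decomposable if for
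every $0<b<1$ there is a characteristic function $\varphi_b$ with $\varphi(\xi)=\varphi(b\xi)\varphi_b(\xi)$.
The next theorem is due to Yamazato \cite{Y78}, see also \cite[Section 53]{Sato}.

\begin{theorem}\label{yam}
Every self-decomposable distribution on $\R$ is unimodal. That is, for some $y_*\in\R$ its distribution
function is convex on $(-\infty,y_*)$ and concave on $(y_*,\infty)$.
\end{theorem}

Let $X_1,\dots,X_n$ be independent standard normal variables, and put
\begin{equation*}
Z_\lambda=\lambda_1X_1^2+\dots+\lambda_nX_n^2,\qquad\lambda\in\R^n\setminus\{0\}.
\end{equation*}
The law of $Z_\lambda$ is absolutely continuous, and its characteristic function is
$\varphi_\lambda(\xi)=\prod_j(1-2\ii\lambda_j\xi)^{-1/2}$.
Gamma distributions are self-decomposable \cite[Section 15]{Sato}, and this property is preserved under
linear combinations of independent variables. So $Z_\lambda$ has a density $\rho_\lambda$ that is
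nondecreasing on $(-\infty,y_*)$ and nonincreasing on $(y_*,\infty)$. With the convention $\rho_\lambda(y_*)=\infty$,
\begin{equation}\label{interval}
\{\rho_\lambda>b\}\ \textrm{ is a bounded interval for every } b>0.
\end{equation}

\section{The admissible polynomials}

\subsection{A gradient field on the space of matrices}

The following vector field will govern the change of the blow-ups from one scale to the next.

\begin{definition}
For $A\in\M\setminus\{0\}$ let
\begin{equation*}
J(A)=\frac n2\int(\theta\cdot A\theta)^+\,d\sigma,\qquad
F(A)=\frac12\int(n\,\theta\otimes\theta-\Id)\,\chi_{\{\theta\cdot A\theta>0\}}\,d\sigma.
\end{equation*}
For $N\in\M$ with $|N|=1$ let $G(N)=F(N)-J(N)N$. We call $N$ an equilibrium if $G(N)=0$.
\end{definition}

\begin{lemma}\label{basic}
Let $A\in\M\setminus\{0\}$.
\begin{enumerate}
\item[i.)] $\sigma(\{|\theta\cdot A\theta|\leq\varepsilon|A|\})\leq C_n\varepsilon^{9/10}$ for all $\varepsilon>0$.
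\item[ii.)] $J$ is $C^1$ on $\M\setminus\{0\}$ with gradient $F$, and $F(A):A=J(A)\geq c_n|A|$ with $c_n>0$.
\item[iii.)] Every orthonormal basis that diagonalizes $A$ also diagonalizes $F(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $i.)$ we may take $|A|=1$ and $A$ diagonal, with entries $\lambda_1\geq\dots\geq\lambda_n$.
Since the trace is zero, $\lambda_1$ and $-\lambda_n$ are bounded below by a positive dimensional constant.
It suffices to estimate the volume of $\{x\in B_1\mid |x\cdot Ax|\leq\varepsilon\}$.
Fix $x_2,\dots,x_{n-1}$ and use the variables $y,z=\sqrt{\lambda_1}\,x_1\pm\sqrt{-\lambda_n}\,x_n$.
The slice is contained in a set of the form $\{|y|,|z|\leq2,\ |yz+a|\leq\varepsilon\}$, whose area is at most
\begin{equation*}
\int_{-2}^2\min\{4,2\varepsilon/|y|\}\,dy\leq C\varepsilon^{9/10}.
\end{equation*}

In particular $\{\theta\cdot A\theta=0\}$ is a null set. By dominated convergence $F$ is continuous, and the
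derivative of $J$ in a direction $B\in\M$ is $F(A):B$. The function $J$ is positive and homogeneous of degree one,
so $ii.)$ follows.

Finally, $F(RAR^T)=RF(A)R^T$ for orthogonal $R$. If $A$ is diagonal, then $F(A)$ commutes with all the
coordinate reflections, and is therefore diagonal.
\end{proof}

By $ii.)$, $G$ is the gradient of $J$ on the unit sphere of $\M$.

The vector $X/|X|$ has law $\sigma$ and is independent of $|X|$, and $\mathbb E|X|^2=n$. So if
$A=\operatorname{diag}(\lambda)$, the diagonal entries of $F(A)$ are
\begin{equation}\label{Fi}
F_i(\lambda)=\frac12\,\mathbb E\big[(X_i^2-1)\chi_{\{Z_\lambda>0\}}\big].
\end{equation}
We use \eqref{Fi} to define $F(\lambda)=(F_1(\lambda),\dots,F_n(\lambda))$ for all $\lambda\in\R^n\setminus\{0\}$,
whether or not the entries of $\lambda$ add up to zero. This map is homogeneous of degree zero, commutes with
permutations of the coordinates, and satisfies $\sum_iF_i=0$. Moreover $F_i(\lambda)=0$ if $\lambda_i=0$.

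\begin{lemma}\label{formula}
If $\lambda_i\neq0$, then
\begin{equation}\label{Psi}
F_i(\lambda)=\lambda_i\Psi_\lambda(\lambda_i),\quad\textrm{where}\quad
\Psi_\lambda(a)=\int_0^\infty\rho_\lambda(-2a\tau)e^{-\tau}d\tau,
\end{equation}
and
\begin{equation}\label{fourier}
F_i(\lambda)=\frac1{2\pi}\int_\R\frac{\lambda_i\,\varphi_\lambda(\xi)}{1-2\ii\lambda_i\xi}\,d\xi.
\end{equation}
\end{lemma}

\begin{proof}
Let $W$ be an exponential variable of mean one, independent of $X$. Multiplying the density of $X_i^2$ by its
argument gives the chi-square density with three degrees of freedom, which is the density of $X_i^2+2W$. Hence
\begin{equation*}
2F_i(\lambda)=\mathbb P(Z_\lambda+2\lambda_iW>0)-\mathbb P(Z_\lambda>0).
\end{equation*}
The right-hand side equals $\int_0^\infty\rho_\lambda(-y)e^{-y/(2\lambda_i)}dy$ if $\lambda_i>0$, and
$-\int_0^\infty\rho_\lambda(y)e^{-y/(2|\lambda_i|)}dy$ if $\lambda_i<0$. The substitution $y=2|\lambda_i|\tau$
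gives \eqref{Psi}.

The number $\Psi_\lambda(\lambda_i)$ is the value at $0$ of the continuous density of $Z_\lambda+2\lambda_iW$.
The characteristic function of this variable is $\varphi_\lambda(\xi)/(1-2\ii\lambda_i\xi)$, which is integrable.
So \eqref{fourier} follows by Fourier inversion.
\end{proof}

\subsection{Classification of the equilibria}

Let $A_{p,q}$ be the diagonal matrix with $Q_{p,q}(x)=x\cdot A_{p,q}x$, and let
\begin{equation*}
\mathcal O_{p,q}=\big\{RA_{p,q}R^T/|A_{p,q}|\ \big|\ R\textrm{ orthogonal}\big\}.
\end{equation*}
These are $n(n-1)/2$ disjoint compact sets.

\begin{proposition}\label{class}
The set of equilibria is the union of the sets $\mathcal O_{p,q}$. Moreover $F(A_{p,q})=A_{p,q}$, and hence
$J=|A_{p,q}|$ on $\mathcal O_{p,q}$.
\end{proposition}

\begin{proof}
Suppose that $A=\operatorname{diag}(\lambda)\in\M\setminus\{0\}$ satisfies $F(A)=bA$ with $b>0$. By \eqref{Psi},
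every nonzero eigenvalue $a$ of $A$ solves
\begin{equation}\label{level}
\Psi_\lambda(a)=b.
\end{equation}
Since the trace is zero, \eqref{level} has a positive and a negative solution.

Assume that $\rho_\lambda\leq b$ a.e. on $(-\infty,0)$. As $\rho_\lambda$ is integrable, the inequality is strict on
a set of positive measure. Then $\Psi_\lambda(a)<b$ for all $a>0$, a contradiction. The same reasoning applies on
$(0,\infty)$. Thus the interval in \eqref{interval} meets both half-lines, and
\begin{equation}\label{origin}
\{\rho_\lambda>b\}\ \textrm{ has endpoints } -y_-<0<y_+.
\end{equation}
For $a>0$ we write
\begin{equation*}
2a\,e^{y_-/(2a)}\big(\Psi_\lambda(a)-b\big)=\int_0^\infty\big(\rho_\lambda(-y)-b\big)\,e^{(y_--y)/(2a)}\,dy.
\end{equation*}
For $y<y_-$ the first factor of the integrand is positive, and the second is strictly decreasing in $a$.
For $y>y_-$ the first factor is nonpositive, and the second is increasing in $a$.
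So the integral is strictly decreasing in $a$, and \eqref{level} has only one positive solution. In the same
way, using $y_+$, it has only one negative solution. If $p$ and $q$ are the multiplicities of these two eigenvalues,
the trace condition gives $A/|A|\in\mathcal O_{p,q}$.

Conversely, the entries of the diagonal matrix $F(A_{p,q})$ are equal in the first $p$ places, equal in the last
$q$ places, zero in between, and their sum is zero. It remains to check that the first $p$ of them add up to $c_{p,q}$.
Let $m=p+q$, and let $X'$ and $X''$ consist of the first $p$ and the last $q$ coordinates of $X$. The ratio
$\beta=|X'|^2/(|X'|^2+|X''|^2)$ has the beta distribution with parameters $p/2$ and $q/2$. It is independent of its
denominator, which has mean $m$, and $Q_{p,q}(X)>0$ exactly when $\beta>p/m$. By \eqref{Fi} the sum in question is
\begin{equation*}
\frac12\,\mathbb E(m\beta-p)^+=\frac{\Gamma(\frac m2)}{\Gamma(\frac p2)\Gamma(\frac q2)}
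\int_{p/m}^1-\frac{d}{dy}\Big(y^{p/2}(1-y)^{q/2}\Big)dy=c_{p,q}.\qedhere
\end{equation*}
\end{proof}

\subsection{Linearization}

This subsection is needed only for Theorems \ref{rate} and \ref{exist}. Fix $(p,q)$, let $\lambda^*$ be the
diagonal of $A_{p,q}$, and put
\begin{equation}\label{gamma}
\gamma=\frac{2}{2+\max\{p,q\}}\leq\frac23.
\end{equation}
We call an index $i$ inner if $p<i\leq n-q$, and outer otherwise. Let $V\subset\R^n$ be the space of vectors whose inner
entries vanish, and let $\hat\lambda$ be the orthogonal projection of $\lambda$ to $V$.

\begin{lemma}\label{lin}
The following holds for $\lambda$ in a neighborhood of $\lambda^*$.
\begin{enumerate}
\item[i.)] If $i$ is inner, then $F_i(\lambda)\operatorname{sign}\lambda_i\geq|\lambda_i|$.
\item[ii.)] If $i$ is outer, then $|F_i(\lambda)-F_i(\hat\lambda)|\leq C|\lambda-\hat\lambda|^{9/10}$.
\item[iii.)] If $\lambda\in V$ and $i<j\leq p$, then
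\begin{equation*}
F_i(\lambda)-F_j(\lambda)=\Big(\frac p{p+2}+O(|\lambda-\lambda^*|)\Big)(\lambda_i-\lambda_j).
\end{equation*}
The same is true for $n-q<i<j$, with $q$ in place of $p$.
\item[iv.)] The restriction of $F$ to $V$ is smooth near $\lambda^*$. Its differential $L:V\to V$ at $\lambda^*$
satisfies $|e^{s(L-\Id)}|\leq Ce^{-\gamma s}$ for $s\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{origin} with $b=1$, there are $y_0,\delta>0$ such that the averages of $\rho_{\lambda^*}$ over
$[-2y_0,-y_0]$ and over $[y_0,2y_0]$ exceed $1+\delta$. Since $Z_\lambda\to Z_{\lambda^*}$ as $\lambda\to\lambda^*$, the
same holds for $\rho_\lambda$ when $\lambda$ is close to $\lambda^*$. By \eqref{interval}, $\rho_\lambda>1+\delta$ on
$[-y_0,y_0]$. Hence $\Psi_\lambda(a)\geq(1+\delta)(1-e^{-y_0/(2|a|)})\geq1$ for small $a\neq0$, which proves $i.)$.

If $i$ is outer, the integrand in \eqref{fourier} at $\hat\lambda$ is bounded by $C(1+|\xi|)^{-2}$, because $p+q\geq2$.
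The product of the inner factors of $\varphi_\lambda$ differs from $1$ by at most
$C\min\{1,|\xi||\lambda-\hat\lambda|\}\leq C(|\xi||\lambda-\hat\lambda|)^{9/10}$. This gives $ii.)$.
The derivatives of the integrand with respect to the outer variables are also bounded by $C(1+|\xi|)^{-2}$,
so $F$ is smooth on $V$ near $\lambda^*$.

For $i<j\leq p$, formula \eqref{fourier} gives
\begin{equation*}
F_i(\lambda)-F_j(\lambda)=(\lambda_i-\lambda_j)\,\frac1{2\pi}\int_\R
\frac{\varphi_\lambda(\xi)\,d\xi}{(1-2\ii\lambda_i\xi)(1-2\ii\lambda_j\xi)},
\end{equation*}
and the factor after $\lambda_i-\lambda_j$ is again smooth on $V$. To evaluate it at $\lambda^*$, let $a=c_{p,q}/p$ and
$b=c_{p,q}/q$. For $k\geq p+2$ let $d_k$ be the density at $0$ of $aY-bY'$, where $Y$ and $Y'$ are independent chi-square
variables with $k$ and $q$ degrees of freedom. The factor equals $d_{p+4}$. Integrating the product of the two gamma
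densities, we find
\begin{equation*}
d_k=C\,\frac{\Gamma(\frac{k+q}2-1)}{\Gamma(\frac k2)}\Big(\frac b{a+b}\Big)^{k/2},
\qquad\frac b{a+b}=\frac p{p+q},
\end{equation*}
with $C$ independent of $k$. Since $F(\lambda^*)=\lambda^*$, we have $d_{p+2}=\Psi_{\lambda^*}(a)=1$. Therefore
$d_{p+4}=\frac{p+q}{p+2}\cdot\frac p{p+q}=\frac p{p+2}$. The last $q$ indices are treated in the same way, and $iii.)$
follows.

The map $L$ commutes with the permutations of the first $p$ and of the last $q$ coordinates. For $i<j\leq p$ the vector
$L(e_i-e_j)$ is odd under the exchange of $i$ and $j$, so it is a multiple of $e_i-e_j$. By $iii.)$ the multiple is
$p/(p+2)$. For $n-q<i<j$ it is $q/(q+2)$. These vectors span a complement in $V$ of the plane $V_0$ of vectors that are
constant on each of the two blocks. This plane is invariant under $L$, and $\sum_iF_i=0$ gives $LV_0\subset\R\lambda^*$.
By homogeneity $L\lambda^*=0$. Thus $L^2=0$ on $V_0$, and
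$|e^{s(L-\Id)}|\leq Ce^{-\gamma s}+C(1+s)e^{-s}$.
\end{proof}

\section{Behavior of the solutions at singular points}

The statements of this section are local. After a translation and a quadratic rescaling, it is enough to prove them
at points of $B_{1/4}$. Let
\begin{equation*}
K=\|f\|_{L^\infty(B_1)}+\|g\|_{L^\infty(B_1)}+\inf_{B\in\M}\|u-x\cdot Bx\|_{L^\infty(B_1)}.
\end{equation*}
By the data we mean $n$, $\omega$, $\inf g$ and an upper bound for $K$.

\subsection{Blow-up procedure}

We use the harmonic second order part of the approximating polynomial in \cite{A16}, and a logarithmic
scale for the radius.

\begin{definition}
For $x_0\in B_{1/4}$, $t\geq2$ and $r=e^{-t}$, let
\begin{equation*}
A(t)=A(x_0,t)=\frac12(D^2u)_{r,x_0}-\frac1{2n}(\Delta u)_{r,x_0}\Id\in\M,
\end{equation*}
and
\begin{equation*}
v_r(x)=\frac{u(x_0+rx)}{r^2}-x\cdot A(t)x.
\end{equation*}
\end{definition}

\begin{lemma}\label{approx}
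If $x_0\in\Sigma\cap B_{1/4}$, then $\|v_r\|_{C^1(\overline{B_1})}\leq C_nK$. If moreover $y\in B_{1/4}$ and
$|y-x_0|\leq r$, then $|A(y,t)-A(x_0,t)|\leq C_nK$.
\end{lemma}

\begin{proof}
Subtracting $x\cdot Bx$ with $B\in\M$ changes neither $\Delta u$ nor the oscillation of $D^2u$. So the estimate in
Theorem \ref{bmo} holds for $u$ with right-hand side $C_{n,l}K$. Since
\begin{equation*}
D^2v_r(x)=D^2u(x_0+rx)-(D^2u)_{r,x_0}+\frac1n(\Delta u)_{r,x_0}\Id,
\end{equation*}
we get $\|D^2v_r\|_{L^{2n}(B_1)}\leq C_nK$. Both $v_r$ and $\nabla v_r$ vanish at the origin, and Morrey's inequality
gives the first estimate. For the second one, compare the averages of $D^2u$ over $B_r(x_0)$ and $B_r(y)$ with the
average over $B_{2r}(x_0)$.
\end{proof}

Thus a point $x_0\in\Sigma\cap B_{1/4}$ is singular exactly when $A(x_0,t)$ is unbounded. The next proposition is a
differential version of the dyadic estimates in \cite{ASW10,ASW12}.

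\begin{proposition}\label{ode}
Let $x_0\in\Sigma\cap B_{1/4}$. Then $A$ is Lipschitz continuous in $t$, with $|A'|\leq C_nK$. For a.e. $t$ with $A(t)\neq0$,
\begin{equation}\label{odeA}
|A'-g(x_0)F(A)|\leq C\big(|A|^{-9/10}+\omega(e^{-t})\big),
\end{equation}
and the eigenvalues $\lambda_1(t)\geq\dots\geq\lambda_n(t)$ of $A(t)$ satisfy
\begin{equation}\label{odel}
|\lambda_i'-g(x_0)F_i(\lambda)|\leq C\big(|A|^{-9/10}+\omega(e^{-t})\big).
\end{equation}
The constant $C$ depends only on the data.
\end{proposition}

\begin{proof}
We first show that for a.e. $t$
\begin{equation}\label{exact}
A'(t)=-\frac12\int(n\,\theta\otimes\theta-\Id)\,\Delta u(x_0+e^{-t}\theta)\,d\sigma.
\end{equation}
It suffices to prove this for an arbitrary smooth function $u$, since the integrated identity passes to limits in
$W^{2,2}$. Fix $B\in\M$, and let $Y(\theta)=\theta\cdot B\theta$ and $h(r)=\int u(x_0+r\theta)Y\,d\sigma$. On the sphere,
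$\Delta_\theta Y=-2nY$ and $B\theta=Y\theta+\frac12\nabla_\theta Y$. By the divergence theorem,
\begin{equation*}
B:(D^2u)_{r,x_0}=\frac nr\int B\theta\cdot\nabla u(x_0+r\theta)\,d\sigma=n\Big(\frac{h'}r+\frac{nh}{r^2}\Big).
\end{equation*}
Therefore
\begin{equation*}
r\frac d{dr}\,B:(D^2u)_{r,x_0}=n\Big(h''+\frac{n-1}rh'-\frac{2n}{r^2}h\Big)=n\int\Delta u(x_0+r\theta)\,Y\,d\sigma,
\end{equation*}
which is \eqref{exact}. In particular $|A'|\leq C_nK$.

By Lemma \ref{approx}, $u(x_0+r\theta)$ has the sign of $\theta\cdot A\theta$ unless $|\theta\cdot A\theta|\leq C_nK$.
By Lemma \ref{basic}, the exceptional set has measure at most $C|A|^{-9/10}$. Hence
\begin{equation}\label{drift}
A'=-\frac12\int(n\,\theta\otimes\theta-\Id)\big(f-g\chi_{\{\theta\cdot A\theta>0\}}\big)\,d\sigma+O(|A|^{-9/10}),
\end{equation}
where $f$ and $g$ are evaluated at $x_0+e^{-t}\theta$. We freeze them at $x_0$ and use
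$\int(n\,\theta\otimes\theta-\Id)\,d\sigma=0$ to obtain \eqref{odeA}.

By Weyl's inequality, the ordered eigenvalues are $1$-Lipschitz functions of a symmetric matrix.
For small $\tau$, the ordered eigenvalues of $A+\tau g(x_0)F(A)$ are $\lambda_i+\tau g(x_0)F_i(\lambda)$. This follows from
Lemma \ref{basic} $iii.)$ and the fact that $F_i=F_j$ when $\lambda_i=\lambda_j$. Comparing this matrix with
$A(t+\tau)$ and letting $\tau\to0$, we deduce \eqref{odel} from \eqref{odeA}.
\end{proof}

\begin{corollary}\label{escape}
There are $M_0,c>0$ and $t_0\geq2$, depending only on the data, with the following property.
If $x_0\in\Sigma\cap B_{1/4}$ and $|A(x_0,t_1)|>M_0$ for some $t_1\geq t_0$, then
\begin{equation*}
|A(x_0,t)|\geq M_0+c(t-t_1)\quad\textrm{for all } t\geq t_1.
\end{equation*}
Such a $t_1$ exists if and only if $x_0\in\Sg$, and $\Sg$ is relatively open in $\Sigma$.
\end{corollary}

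\begin{proof}
By \eqref{odeA} and Lemma \ref{basic} $ii.)$,
\begin{equation}\label{size}
|A|'=g(x_0)J(A/|A|)+O\big(|A|^{-9/10}+\omega(e^{-t})\big).
\end{equation}
If $M_0$ and $t_0$ are large, this is at least $c=\frac12c_n\inf g$ as long as $|A|>M_0$ and $t\geq t_0$.
The remaining claims follow from Lemma \ref{approx} and the continuity of $A(x,t_1)$ in $x$.
\end{proof}

\subsection{Uniqueness of the blow-ups}

Fix $x_0\in\Sg\cap B_{1/4}$. In the rest of this section the constants may depend on $u$ and $x_0$.
By Corollary \ref{escape} there are a neighborhood $U$ of $x_0$ and $T\geq2$ such that
\begin{equation}\label{linear}
ct\leq|A(x,t)|\leq Ct\quad\textrm{for } x\in\Sigma\cap U,\ t\geq T.
\end{equation}
For such $x$ let $N=A/|A|$, and introduce a new time $s$ by $ds=g(x)|A|^{-1}dt$. By \eqref{linear}, $ds$ is comparable
to $dt/t$, and so $s\to\infty$ as $t\to\infty$. Projecting \eqref{odeA} to the tangent space of the unit sphere gives
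\begin{equation}\label{flow}
\frac{dN}{ds}=G(N)+e,\qquad|e|\leq C\varepsilon(t),\qquad\varepsilon(t):=t^{-9/10}+\omega(e^{-t}),
\end{equation}
and consequently
\begin{equation}\label{lyap}
\frac{d}{ds}J(N)\geq|G(N)|^2-|G(N)|\,|e|.
\end{equation}
Condition \eqref{dini} says precisely that
\begin{equation*}
\eta(t):=\int_t^\infty\varepsilon(\tau)\frac{d\tau}\tau<\infty.
\end{equation*}
We can now state and prove the main result.

\begin{theorem}\label{main}
Let $n\geq2$, let $u$ solve \eqref{eq}, and let $x_0\in\Sg$. There are a unique pair of integers $p,q\geq1$ with
$p+q\leq n$, and orthogonal matrices $R_r$, such that
\begin{equation}\label{limit}
\lim_{r\to0}\Big\|\frac{u(x_0+rx)}{r^2|\ln r|}-g(x_0)Q_{p,q}(R_rx)\Big\|_{C^1(\overline{B_1})}=0.
\end{equation}
If \eqref{dini} holds, and in particular for equation \eqref{model}, then $R_r=R$ can be chosen independent of $r$.
\end{theorem}

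\begin{proof}
We begin by showing that $J(N(s))$ converges. By Proposition \ref{class}, $J$ has finitely many critical values on the unit
sphere. If there were no limit, we could find a regular value $a$ strictly between the lower and the upper limit. For some
$\delta>0$ we have $|G|\geq\delta$ on $\{|J-a|\leq\delta\}$. Since $e\to0$, \eqref{lyap} shows that for large $s$ the function
$J(N(s))$ increases whenever it is within $\delta$ of $a$. So it cannot pass from above $a$ to below $a$, a contradiction.

Next, $G(N(s))\to0$. Indeed, this function of $s$ is uniformly continuous. If it did not tend to zero, there would be a
$\delta>0$ and arbitrarily late intervals of a fixed length on which $|G|\geq\delta$ and $|e|\leq\delta/2$. By \eqref{lyap},
$J(N)$ would increase by a fixed amount on each of them, which is impossible.

Thus the continuous curve $N$ approaches the set of equilibria. By Proposition \ref{class}, it approaches exactly one of
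the disjoint compact sets $\mathcal O_{p,q}$. Then \eqref{size} gives $|A(t)|/t\to g(x_0)|A_{p,q}|$. In terms of the ordered
eigenvalues,
\begin{equation}\label{eigen}
\frac{\lambda(t)}{t}\to g(x_0)\lambda^*,
\end{equation}
where $\lambda^*$ is the diagonal of $A_{p,q}$. Together with Lemma \ref{approx}, this proves \eqref{limit}.

It remains to control the eigenspaces. The spectrum of a symmetric matrix $N$ close to $\mathcal O_{p,q}$ splits into separated
groups: the $p$ largest eigenvalues, the $q$ smallest ones, and $n-p-q$ eigenvalues close to zero. Let $P_+(N)$ and $P_-(N)$ be
the spectral projections for the first two groups. They are contour integrals of the resolvent, so they are smooth
functions of $N$ near $\mathcal O_{p,q}$. By Lemma \ref{basic} $iii.)$, $N$ and $G(N)$ are diagonal in a common basis.
Hence $P_\pm(N+\tau G(N))=P_\pm(N)$ for small $\tau$, and the derivative of $P_\pm$ in the direction $G(N)$ vanishes.
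By \eqref{flow}, as long as $N$ is close to $\mathcal O_{p,q}$,
\begin{equation}\label{rot}
\Big|\frac d{dt}P_\pm(N(t))\Big|\leq C\,\frac{\varepsilon(t)}t.
\end{equation}
If \eqref{dini} holds, then $P_\pm(N(t))$ converge to mutually orthogonal projections $P^\infty_\pm$ of ranks $p$ and $q$, and
\begin{equation}\label{total}
\Big|\frac{A(t)}t-g(x_0)c_{p,q}\Big(\frac{P_+^\infty}p-\frac{P_-^\infty}q\Big)\Big|
\leq\Big|\frac{\lambda(t)}t-g(x_0)\lambda^*\Big|+C\eta(t)\to0.
\end{equation}
One more application of Lemma \ref{approx} finishes the proof.
\end{proof}

The polynomial $Q_{p,q}$ changes sign near each of its zeros. So under \eqref{dini} the sets $r^{-1}(\partial\{u>0\}-x_0)$
converge locally in the Hausdorff distance to the cone $\{Q_{p,q}(Rx)=0\}$.

\subsection{The rate of convergence}

\begin{theorem}\label{rate}
Let $f$ and $g$ be H\"older continuous, let $x_0\in\Sg$ have type $(p,q)$, and let $\gamma$ be given by \eqref{gamma}.
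Then there is a constant $C=C(u,x_0)$ such that for small $r$
\begin{equation*}
\Big\|\frac{u(x_0+rx)}{r^2|\ln r|}-g(x_0)Q_{p,q}(Rx)\Big\|_{C^1(\overline{B_1})}\leq C|\ln r|^{-\gamma}.
\end{equation*}
\end{theorem}

\begin{proof}
Dividing $u$ by $g(x_0)$, we may assume that $g(x_0)=1$. Now $\varepsilon(t)$ and $\eta(t)$ are $O(t^{-9/10})$. By
\eqref{total} and Lemma \ref{approx}, it suffices to prove that $\mu=\lambda(t)/t$ satisfies $|\mu-\lambda^*|\leq Ct^{-\gamma}$.
In this proof we use the time $s=\ln t$. By \eqref{odel} and \eqref{eigen},
\begin{equation}\label{mu}
\frac{d\mu}{ds}=F(\mu)-\mu+O(e^{-9s/10}),
\end{equation}
and $\mu\to\lambda^*$.

If $i$ is inner, then Lemma \ref{lin} $i.)$ gives $\frac d{ds}|\mu_i|\geq-Ce^{-9s/10}$ for a.e. large $s$. Since
$\mu_i\to0$, integration from $s$ to infinity yields $|\mu_i(s)|\leq Ce^{-9s/10}$.

Let $\zeta=\hat\mu-\lambda^*\in V$. By Lemma \ref{lin} $ii.)$ and $iv.)$, and since $(9/10)^2>4/5$,
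\begin{equation*}
\frac{d\zeta}{ds}=(L-\Id)\zeta+O(|\zeta|^2)+O(e^{-4s/5}).
\end{equation*}
The variation of constants formula gives, for large $s_0$ and $s\geq s_0$,
\begin{equation}\label{duhamel}
|\zeta(s)|\leq Ce^{-\gamma(s-s_0)}|\zeta(s_0)|+C\int_{s_0}^se^{-\gamma(s-\tau)}\big(|\zeta(\tau)|^2+e^{-4\tau/5}\big)\,d\tau,
\end{equation}
with $C$ independent of $s_0$. Choose $s_0$ so that $C|\zeta|\leq\gamma/4$ on $[s_0,\infty)$. As $\gamma<4/5$, Gronwall's
inequality for $e^{\gamma s}|\zeta(s)|$ shows that $\zeta=O(e^{-3\gamma s/4})$. Inserting this in \eqref{duhamel}, we get
$\zeta=O(e^{-\gamma s})$.
\end{proof}

\subsection{The structure of the singular set}

Let $\Sg_{p,q}$ be the set of singular points of type $(p,q)$. For equation \eqref{model}, the cases $n=3$ and $p=q=1$ of
the next theorem are due to \cite{ASW12,ASW13}.

\begin{theorem}\label{strata}
Assume \eqref{dini}, and let $x_0\in\Sg_{p,q}$. If $p+q=n$, then $x_0$ is an isolated point of $\Sigma$. If $p+q<n$, then in a
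neighborhood of $x_0$ the set $\Sg_{p,q}$ is contained in a $C^1$ manifold of dimension $n-p-q$.
\end{theorem}

\begin{proof}
If $p+q=n$, then $\nabla Q_{p,q}\neq0$ on $\partial B_1$, and the claim follows from \eqref{limit}. Let $p+q<n$.

We first make \eqref{rot} uniform in the base point. Choose $\delta>0$ so that $\{\dist(N,\mathcal O_{p,q})\leq2\delta\}$ lies in
the region where $P_\pm$ are smooth, and contains no equilibria outside $\mathcal O_{p,q}$. In the shell
$\delta\leq\dist(N,\mathcal O_{p,q})\leq2\delta$ the function $|G|$ has a positive lower bound, while $|dN/ds|\leq C$.
So a trajectory that crosses the shell has $\int|G|^2ds\geq\kappa$, for a fixed $\kappa>0$. On the other hand, for
$x\in\Sg_{p,q}\cap U$, integration of \eqref{lyap} gives
\begin{equation*}
\int_{\{t\geq T\}}|G(N(x,t))|^2\,ds\leq|A_{p,q}|-J(N(x,T))+C\eta(T).
\end{equation*}
We increase $T$ and then shrink $U$, so that the right-hand side is less than $\kappa$, and
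$\dist(N(x,T),\mathcal O_{p,q})<\delta$. This is possible because $N(x_0,t)$ approaches $\mathcal O_{p,q}$ and $N(x,T)$ is
continuous in $x$. Then $N(x,t)$ stays within $2\delta$ of $\mathcal O_{p,q}$ for $t\geq T$. Write $P=P_++P_-$, and let
$P_x$ be the limit of $P(N(x,t))$. By \eqref{rot},
\begin{equation}\label{unif}
|P(N(x,t))-P_x|\leq C\eta(t)\quad\textrm{for } x\in\Sg_{p,q}\cap U,\ t\geq T.
\end{equation}

Now take $x,y\in\Sg_{p,q}\cap U$ with $|x-y|=e^{-t}$ and $t\geq T$. Since $\nabla u(y)=0$, Lemma \ref{approx} and
\eqref{linear} give
\begin{equation*}
|N(x,t)-N(y,t)|\leq\frac Ct,\qquad|N(x,t)(y-x)|\leq\frac Ct|y-x|.
\end{equation*}
The eigenvalues of $N$ on the range of $P(N)$ are bounded away from zero, and $1/t\leq\eta(t)$. Hence, by \eqref{unif},
\begin{equation}\label{jets}
|P_x-P_y|+\frac{|P_x(y-x)|}{|y-x|}\leq C\eta\Big(\ln\frac1{|y-x|}\Big).
\end{equation}

Shrink $U$ so that \eqref{jets} holds for all pairs of distinct points of $\Sg_{p,q}\cap U$, with right-hand side at most
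$1/4$. Let $H=\ker P_{x_0}$. Then $|P_{x_0}(y-x)|\leq\frac12|y-x|$, so $\Sg_{p,q}\cap U$ is the graph of a Lipschitz map
$\phi:D\to H^\perp$, for some $D\subset H$. For $x=z+\phi(z)$, the space $\ker P_x$ is the graph of a linear map
$\Phi(z):H\to H^\perp$, which is a Lipschitz function of $P_x$. If $y=z'+\phi(z')$, then the vector
\begin{equation*}
w=\phi(z')-\phi(z)-\Phi(z)(z'-z)\in H^\perp
\end{equation*}
satisfies $\frac34|w|\leq|P_xw|=|P_x(y-x)|$. So \eqref{jets} implies the hypothesis of Theorem \ref{whitney}, and the graph
of the extension of $\phi$ is the required manifold.
\end{proof}

\section{Optimality of the results}

\subsection{Existence of singularities of every type}

We construct solutions by regularization and a fixed point argument, as in \cite{AW06}.

\begin{lemma}\label{fixed}
Let $f\in C(\overline{B_1})$, $f\leq0$, and $A_0\in\M$. There is a solution of $\Delta u=f-\chi_{\{u>0\}}$ in $B_1$ with
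$0\in\Sigma$ and
\begin{equation*}
\|u-x\cdot A_0x\|_{W^{2,2n}(B_1)}\leq C_n(1+\|f\|_{L^\infty(B_1)}).
\end{equation*}
In particular $K$ and $|A(0,2)-A_0|$ are bounded independently of $A_0$.
\end{lemma}

\begin{proof}
Let $h_k(y)=\min\{1,ky^+\}$. Given $v\in C^1(\overline{B_1})$, solve $\Delta w=f-h_k(x\cdot A_0x+v)$ in $B_1$ with $w=0$ on
$\partial B_1$. The map $v\mapsto w-w(0)-\nabla w(0)\cdot x$ is continuous on $C^1(\overline{B_1})$. Its range is bounded in
$W^{2,2n}(B_1)$ by $C_n(1+\|f\|_{L^\infty})$, and hence precompact. By Schauder's theorem it has a fixed point $v_k$.

Through a subsequence, $x\cdot A_0x+v_k$ converges to a function $u$ in $C^1(\overline{B_1})$ and weakly in $W^{2,2n}(B_1)$.
Then $0\in\Sigma$ and $\Delta u=f-h$, where $\chi_{\{u>0\}}\leq h\leq\chi_{\{u\geq0\}}$. Almost everywhere on $\{u=0\}$ we
have $\Delta u=0$, and so $0\leq h=f\leq0$ there. Thus $h=\chi_{\{u>0\}}$ a.e.
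\end{proof}

\begin{theorem}\label{exist}
For all $p,q\geq1$ with $p+q\leq n$ there is a solution of \eqref{model} with $0\in\Sg_{p,q}$. If $(p,q)\neq(1,1)$, it can
be chosen so that, for some $c>0$ and all small $r$,
\begin{equation*}
\sup_{x\in B_1}\Big|\frac{u(rx)}{r^2|\ln r|}-Q_{p,q}(Rx)\Big|\geq c|\ln r|^{-\gamma}.
\end{equation*}
\end{theorem}

\begin{proof}
We may assume that $n=p+q$, since a solution can be extended as a constant in the remaining variables. Apply Lemma
\ref{fixed} with $f=0$ and
\begin{equation*}
A_0=M\operatorname{diag}\big(\lambda^*+\kappa(e_1-e_p)\big).
\end{equation*}
We will choose $\kappa>0$ small and then $M$ large. The constants $C$ below are independent of both. Let $\lambda(t)$ be the
ordered eigenvalues of $A(0,t)$, and put
\begin{equation*}
s=\ln(t-2+M),\qquad s_0=\ln M,\qquad\mu=e^{-s}\lambda,\qquad\zeta=\mu-\lambda^*.
\end{equation*}
Then $\zeta(s_0)=\kappa(e_1-e_p)+O(1/M)$. As long as $|\zeta|\leq\kappa^{3/4}$, the norm $|A|$ is comparable to $e^s$, so
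\eqref{odel} implies \eqref{mu} and \eqref{duhamel}. The latter gives
\begin{equation*}
|\zeta(s)|\leq C(\kappa+\kappa^{3/2}+M^{-4/5})\leq\tfrac12\kappa^{3/4}.
\end{equation*}
By continuity $|\zeta|\leq\kappa^{3/4}$ for all $s\geq s_0$. Hence $0\in\Sg$, and by \eqref{eigen} its type is $(p,q)$.

For the lower bound suppose that $p\geq q$ and $p\geq2$. If $q>p$, we perturb the last $q$ entries of $\lambda^*$ instead and
argue in the same way. Integrating \eqref{duhamel} in $s$ over finite intervals and absorbing the quadratic term, we get
$\int_{s_0}^\infty|\zeta|\,ds\leq C$. By \eqref{mu} and Lemma \ref{lin} $iii.)$, the gap $y=\mu_1-\mu_p$ solves
\begin{equation*}
\frac{dy}{ds}=-k(s)y+O(e^{-9s/10}),\qquad k(s)=\gamma+O(|\zeta(s)|).
\end{equation*}
The integrating factor $\Theta(s)=\exp\int_{s_0}^sk$ is comparable to $e^{\gamma(s-s_0)}$. Therefore
\begin{equation*}
\Theta(s)y(s)\geq y(s_0)-C\int_{s_0}^\infty e^{\gamma(\tau-s_0)}e^{-9\tau/10}d\tau\geq2\kappa-CM^{-9/10}\geq\kappa.
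\end{equation*}
So $(\lambda_1-\lambda_p)/t\geq ct^{-\gamma}$ for large $t$. The $p$ largest eigenvalues of the limit of $A(t)/t$ are equal, and
hence $A(t)/t$ is at distance at least $ct^{-\gamma}/2$ from its limit. The error coming from Lemma \ref{approx} is only
$O(1/t)$, and the claim follows.
\end{proof}

\subsection{A counterexample in case the integral condition fails}

Let $\omega$ be a concave modulus of continuity for which the integral in \eqref{dini} diverges. We construct a solution of
\eqref{eq}, with $g=1$ and with $f$ of modulus $\omega$, whose blow-up at a singular point is not unique. As above, it is
enough to do this for $n=2$. Put
\begin{equation*}
\psi(t)=\int_0^t\frac{\omega(e^{-\tau})}{1+\tau}\,d\tau,
\end{equation*}
so that $\psi$ increases to infinity. In polar coordinates $(r,\vartheta)$, define
\begin{equation*}
f=a\,\omega(r)\cos\big(2\vartheta-\psi(-\ln r)\big)-a\,\omega(1)\leq0.
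\end{equation*}
The gradient of the cosine is bounded by $C/r$. For $0<|y|\leq|x|$, the concavity of $\omega$ gives
\begin{equation*}
|f(x)-f(y)|\leq a\,\omega(|x-y|)+Ca\,\omega(|y|)\min\Big\{1,\frac{|x-y|}{|y|}\Big\}\leq Ca\,\omega(|x-y|).
\end{equation*}
We fix $a>0$ so small that $f$ has modulus $\omega$. Let $u$ be given by Lemma \ref{fixed}. Since $|A(0,t_0)-A_0|$ is bounded
independently of $A_0$, Corollary \ref{escape} shows that $0\in\Sg$ if $|A_0|$ is large. For large $t$ write
\begin{equation*}
A(t)=|A(t)|\,N_{\phi(t)},\qquad
N_\phi=\frac1{\sqrt2}\begin{pmatrix}\cos\phi&\sin\phi\\ \sin\phi&-\cos\phi\end{pmatrix},
\end{equation*}
with a locally Lipschitz angle $\phi$. In the plane every unit matrix of $\M$ belongs to $\mathcal O_{1,1}$, so $F(A)$ is
parallel to $A$. Since $c_{1,1}=1/(2\pi)$, \eqref{eigen} gives $|A(t)|/t\to\sqrt2/(2\pi)$.
We have $2\theta\otimes\theta-\Id=\sqrt2N_{2\vartheta}$, and \eqref{drift} becomes
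\begin{equation*}
A'=F(A)-\frac{\sqrt2}4\,a\,\omega(e^{-t})N_{\psi(t)}+O(t^{-9/10}).
\end{equation*}
Taking the scalar product with $N_{\phi+\pi/2}$, we obtain
\begin{equation*}
\phi'=-\Big(\frac{\pi a}2+o(1)\Big)\psi'\sin(\psi-\phi)+O(t^{-19/10}).
\end{equation*}
Suppose that $\phi(t)\to\phi_\infty$. Integrate over the time interval on which $\psi-\phi_\infty$ runs from $2\pi j$ to
$2\pi j+\pi$. As $j\to\infty$, the increment of $\phi$ over this interval tends to $-\pi a\neq0$, a contradiction.

Hence $A(t)/t$ has no limit, and by Lemma \ref{approx} neither has $u(rx)/(r^2|\ln r|)$. Every subsequential limit is a cross
by Theorem \ref{main}, but its orientation depends on the subsequence.

\end{document}
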